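# Finite-size scaling and the extinction time of the critical contact process on a torus in $d>4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spread-out contact process on a torus of volume $V$ in dimensions $d>4$, at the critical point of $\mathbb Z^d$ and in a window of width $V^{-1/2}$ around it. With time and population measured in units of $\sqrt V$, the infection is spatially uniform and its size converges to the logistic Feller diffusion, as on the complete graph. This proves the finite-size scaling predicted for directed percolation above its upper critical dimension. We deduce the limit law and mean of the extinction time, and the exact profile of the plateau of the two-point function. The proof isolates the zero Fourier mode, following the strategy of Park for the $|\varphi|^4$ model.

## 1 Introduction and main results

The contact process is the basic model of a phase transition into an absorbing state. On a finite graph it always dies out, and the transition is seen in the time this takes. In a box of volume $V$, the extinction time is of order $\log V$ in the subcritical phase and exponential in $V$ in the supercritical phase [Li, §I.3]. The critical case is much less understood. Polynomial bounds are available for $d=1$ [DST], and we know of no result identifying the order of the extinction time for any $d\ge2$.

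For $d>4$, the lace expansion shows that the critical spread-out process on $\mathbb Z^d$ behaves like a critical branching random walk [S, HS1, HS2, HHo]. This description is inadequate on a torus, where unrelated lineages are forced to compete. Janssen, Schaub and Schmittmann [JSS] and Lübeck and Janssen [LJ] predicted that the competition acts only through the zero Fourier mode, which should obey the stochastic equation of the complete graph. For the complete graph itself, that equation and the extinction time are known rigorously [DL, F].

In equilibrium models, the influence of the torus has been established up to constants for percolation [HH, HMS] and the Ising model [LPS]. Park [P] obtained exact limits for the weakly coupled $|\varphi|^4$ model. His key step is to show that the non-zero modes can be removed, which leaves a finite-dimensional problem for the spatial average. The solution of that problem is the complete-graph law, and it produces a plateau in the two-point function. We carry out this reduction for the contact process, and so prove the prediction of [JSS, LJ] for spread-out models.

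### 1.1 Definition of the model

Let $d\ge5$, and let $D$ be the uniform distribution on $\{x\in\mathbb Z^d:0<\|x\|_\infty\le R\}$. In the contact process, an infected site $x$ infects $y$ at rate $\lambda D(y-x)$ and recovers at rate $1$. Let $\lambda_c$ be the critical value on $\mathbb Z^d$. For $L>2R$, put
$$\Lambda=(\mathbb Z/L\mathbb Z)^d,\qquad V=L^d,\qquad n=\sqrt V .$$

**Definition 1.1.** Fix $a\in\mathbb R$. We write $\xi^A_t$ for the contact process on $\Lambda$ started from $A$, with $\lambda=\lambda_c$ and recovery rate $1-a/n$. We write $\eta_t$ for the process on $\mathbb Z^d$ with the same rates, started from the origin. When $a=0$, its law is denoted by $\mathbb P^0$.

Up to a time change, this is the usual process with $\lambda=\lambda_c/(1-a/n)$. We always assume that $R$ is large enough for Theorem 2.1 below to apply. There are then $\alpha,\sigma>0$ with
$$\mathbb E^0|\eta_t|\to\alpha,\qquad \mathbb E^0|\eta_t|^2\sim\alpha\sigma^2t\qquad(t\to\infty).\tag{1.1}$$
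A third constant $\upsilon>0$, also depending only on $d$ and $R$, is constructed in Proposition 2.3.

### 1.2 Limiting scales and the limiting diffusion

Let $b=\sigma^2/(2\sqrt\alpha)$ and $\theta=\upsilon a/b$. The logistic Feller diffusion is the solution of
$$d\mathcal X_t=(\theta\mathcal X_t-\mathcal X_t^2)\,dt+\sqrt{2\mathcal X_t}\,dB_t .$$
It is absorbed at $0$ at a finite time $\mathcal T$. It is monotone in its starting point $x$, and as $x\uparrow\infty$ it converges to a process that is finite and continuous for $t>0$ [La]. We write $\mathbf E_x$ for expectation, $x\in[0,\infty]$. The scale function and speed measure give, for $h\ge0$,
$$\mathbf E_x\int_0^{\mathcal T}h(\mathcal X_t)\,dt=\int_0^\infty\frac{h(y)}y\int_0^{x\wedge y}e^{\theta(y-z)-(y^2-z^2)/2}\,dz\,dy.\tag{1.2}$$
The rescaled process $X_t=\sqrt\alpha\,\mathcal X_{bt}$ has generator
$$\mathcal L=\tfrac12\sigma^2x\,\partial_x^2+(\upsilon ax-\kappa x^2)\,\partial_x,\qquad\kappa=\frac{\sigma^2}{2\alpha}.$$

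### 1.3 Two-point function and plateau

On $\mathbb Z^d$, the critical two-point function decays like $t^{-d/2}$. On the torus it levels off at height $\alpha/V$ after a time of order $L^2$ (Proposition 3.3). The next theorem describes the plateau on the time scale $n$.

**Theorem 1.2.** *The limit $\Phi(t)=\lim_{x\downarrow0}x^{-1}\mathbf E_x\mathcal X_t$ exists. For each $t>0$, uniformly in $x\in\Lambda$,*
$$\lim_{L\to\infty}V\,\mathbb P(x\in\xi^0_{tn})=\alpha\,\Phi(bt).$$
*The torus susceptibility satisfies*
$$\int_0^\infty\mathbb E|\xi^0_t|\,dt\sim\frac\alpha b\sqrt V\int_0^\infty e^{\theta y-y^2/2}\,dy .$$

### 1.4 Torus scaling limit

**Theorem 1.3.** *Let $f$ be continuous on $(\mathbb R/\mathbb Z)^d$, and let $X$ start from $\infty$. As $L\to\infty$, in the sense of finite-dimensional distributions,*
$$\Big(\frac1n\sum_{x\in\xi^\Lambda_{tn}}f(x/L)\Big)_{t>0}\Longrightarrow\Big(X_t\int f\Big)_{t>0}.$$

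**Corollary 1.4.** *Let $\mathcal T_L$ be the extinction time of $\xi^\Lambda$. Then $b\mathcal T_L/\sqrt V$ converges in law, with all moments, to $\mathcal T$ started from $\infty$. At the critical point $a=0$,*
$$\mathbb E\,\mathcal T_L\sim b^{-1}(\pi/2)^{3/2}\sqrt V .$$

*Proof.* Theorem 1.3 gives $\liminf\mathbb P(\mathcal T_L>tn)\ge\mathbf P_\infty(X_t>0)$. By Proposition 2.2 and Lemma 2.4, one site has descendants after time $sn$ with probability at most $C/(sn)$. Hence
$$\limsup\mathbb P(\mathcal T_L>(t+s)n)\le\mathbf E_\infty\min(1,CX_t/s)\le\mathbf P_\infty(X_t>0).$$
This proves convergence in law. By monotonicity, $t\mapsto\mathbb P(\mathcal T_L>t)$ is submultiplicative, so $\mathcal T_L/n$ has uniformly exponential tails and the moments converge. Finally, (1.2) with $h=1$, $\theta=0$ and $z=vy$ gives $\int_0^1\int_0^\infty e^{-y^2(1-v^2)/2}\,dy\,dv=(\pi/2)^{3/2}$. ∎

### 1.5 Open problems

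**(1) Nearest-neighbour models.** The assumption that $R$ is large enters only through Theorem 2.1. Its estimates are expected for every $R\ge1$.

**(2) Dimension four.** We expect the same limit when $d=4$, with logarithmic corrections to the scales.

### 1.6 Outline of the method

In [P] the non-zero modes are integrated out by a renormalisation group. We use a second moment argument instead. Section 2 collects estimates on $\mathbb Z^d$ and transfers them to the torus.

Section 3 shows that a long infection path carries on average $\alpha$ intermediate points per unit time. This gives an approximate Chapman–Kolmogorov equation, under which the non-zero modes contract. Counting intermediate points to prove mixing is an idea from the work of Aizenman and Duminil-Copin on random currents [ADC].

Section 4 shows that the process remembers only its zero mode, so that it can be restarted from a sparse Bernoulli set. This is similar in spirit to the finite systems scheme of [CG]. Section 5 computes the generator of the zero mode, where duality expresses the strength of the competition through $\sigma^2$. Section 6 treats the plateau.

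### 1.7 Notation

Constants $c,C$ may depend on $d,R,a$ and on parameters declared fixed, but not on $L$. The symbol $o(1)$ refers to $L\to\infty$ and is uniform in the sets, sites and times in the stated ranges. We put
$$\tau_t(x)=\mathbb P(x\in\eta_t),\qquad p_t(A,x)=\mathbb P(x\in\xi^A_t),\qquad m_t(A)=\mathbb E|\xi^A_t|,$$
and omit $A$ when $A=\{0\}$. The set $\Pi(x)$ contains each site of $\Lambda$ independently with probability $x/(\alpha n)$. Finally,
$$T_0=L^{11/5},\qquad T_*=L^{12/5}.$$
Since $d\ge5$, we have $L^2\ll T_0\ll T_*\ll n$.

## 2 Estimates in infinite volume

### 2.1 Graphical construction

We use the usual Poisson processes of arrows and recovery marks. An open path moves forward in time, may follow arrows, and avoids recovery marks. We write $S\xrightarrow{t}A$ if an open path joins $S\times\{0\}$ to $A\times\{t\}$. Four standard facts will be used [Li, BG].

- Disjoint time intervals are independent.
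- Duality: $\mathbb P(S\xrightarrow{t}A)=\mathbb P(A\xrightarrow{t}S)$.
- Harris's inequality: increasing functions are positively correlated.
- The BK inequality: the probability that connections are realised by disjoint paths is at most the product of their probabilities.

Two open paths can separate or join only at an arrow. By a *diagrammatic bound* we mean summing over these arrows with the Mecke formula and applying independence and BK to the pieces in between.

### 2.2 The critical point and its window

The following published results are our only input from the lace expansion.

**Theorem 2.1.** *Let $d\ge5$ and $R\ge R_0(d)$. Parts (i)–(iii) concern $a=0$.*

*(i) [HS1, Theorem 1.1] $\mathbb E^0|\eta_t|$ has a finite positive limit, $\sum_x|x|^2\tau_t(x)\le C(1+t)$, and $\sup_x\tau_t(x)\le C(1+t)^{-d/2}$.*

*(ii) [HS2] $t^{-1}\mathbb E^0|\eta_t|^2$ has a finite positive limit.*

*(iii) [HHo] $\mathbb P^0(\eta_t\neq\emptyset)\le C/t$.*

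*(iv) [BW, S] With recovery rate $1+\varepsilon$, where $0<\varepsilon\le1$, we have $\int_0^\infty\mathbb E|\eta_t|\,dt\le C/\varepsilon$.*

Let $g_t(x)=(1+t)^{-d/2}\big(1+|x|^2/(1+t)\big)^{-d}$.

**Proposition 2.2.** *Fix $K$. For $t\le Kn$ and $j\le4$,*
$$\tau_t\le Cg_t,\qquad\mathbb E|\eta_t|^j\le C(1+t)^{j-1},\qquad\mathbb P(\eta_t\ne\emptyset)\le C/t,\qquad\big|\mathbb E|\eta_t|-\mathbb E^0|\eta_t|\big|\le Ct/n .$$

*Proof.* Let $r\le r'$ be the two recovery rates $1$ and $1-a/n$. The process with rate $r'$ is obtained by adding marks at rate $\varepsilon=|a|/n$. These marks cut a path that is open for $r$ into paths that are open for $r'$, so
$$\tau^{(r)}_t\le\sum_{j\ge0}\varepsilon^j\int_{0<t_1<\dots<t_j<t}\tau^{(r')}_{t_1}*\tau^{(r')}_{t_2-t_1}*\dots*\tau^{(r')}_{t-t_j}.$$
As $r'\ge1$, the $j$th integrand has mass at most $C^{j+1}$, second moment at most $C^{j+1}(j+1+t)$, and supremum at most $C^{j+1}(1+t/(j+1))^{-d/2}$. Thus $\tau_t$ obeys the upper bounds of Theorem 2.1(i), and the terms $j\ge1$ have total mass $O(t/n)$. This proves the last claim. The moment bounds follow from the bounded mean and the tree-graph inequality [AN].

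Let $\psi(t)=\mathbb P(\eta_t\ne\emptyset)$ and $a>0$. If the critical process dies by time $t/2$, a surviving path meets an added mark before then. Hence $\psi(t)\le C/t+C(t/n)\psi(t/2)$. By induction $t\psi(t)$ is bounded for $t\le cn$, and monotonicity extends this to $t\le Kn$. For $a\le0$ the bound is immediate.

It remains to bound the spatial tails. Let $M_k(t)=\sum_xx_1^k\tau_t(x)$, and choose an even $k\ge2d$ with $2\sup_{t\le Kn}M_0(t)<2^{k/2}$. The Markov property gives $\tau_{2t}\le\tau_t*\tau_t$. Odd moments vanish, and Hölder's inequality interpolates the intermediate ones between $M_2$ and $M_k$. So
$$M_k(2t)\le2M_0(t)M_k(t)+CM_2(t)^{k/(k-2)}M_k(t)^{(k-4)/(k-2)}.$$
Thus $w(t)=t^{-k/2}M_k(t)$ satisfies $w(2t)\le(1-c)w(t)+Cw(t)^{(k-4)/(k-2)}$ for $t\ge1$. Since $M_k$ is bounded on $[0,2]$, we get $M_k(t)\le C(1+t)^{k/2}$. Now use $\tau_{2t}(x)\le2\|\tau_t\|_\infty\sum_{|y|\ge|x|/2}\tau_t(y)$. ∎

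**Proposition 2.3.** *There is $\upsilon\ge0$, independent of $a$, such that for fixed $\delta\in(0,1]$,*
$$\mathbb E|\eta_{\delta n}|=\alpha(1+\upsilon a\delta)+O(\delta^2)+o(1).$$

This is proved in Appendix A. That $\upsilon>0$ is shown at the end of Section 6 and is not used before.

### 2.3 Comparison with the torus

Let $\bar g_t(x)=\sum_{u\in\mathbb Z^d}g_t(x+Lu)$, where $x\in\Lambda$ is identified with a representative closest to the origin. Elementary sums give
$$\sum_xg_t(x)\le C,\qquad g_s*g_t\le Cg_{s+t},\qquad\bar g_t(x)\le g_t(x)+\frac CV,\qquad\int_0^\infty g_t(x)\,dt\le\frac C{(1+|x|)^{d-2}}.\tag{2.1}$$
A shift of $x$ by one arrow changes $g_t(x)$ by a bounded factor, so such shifts can be ignored in diagrammatic bounds.

**Lemma 2.4.** *One can couple $\xi^A$ with independent copies $(\eta^x)_{x\in A}$ of $\eta$ so that $|\xi^A_t|\le\sum_{x\in A}|\eta^x_t|$. For $t\le Kn$,*
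$$p_t\le C\bar g_t,\qquad0\le\mathbb E|\eta_t|-m_t\le Ct^2/V .$$

*Proof.* We adapt the unwrapping coupling of [HH]. Start copy $x$ from a lift of $x$, and call the initial particles active. An active particle remains so until it recovers. When it sends an arrow to $y$, the particle at $y$ in the same copy becomes active, provided no active particle of any copy projects to the same site of $\Lambda$. The active particles project injectively onto a contact process on $\Lambda$. This gives the coupling and the bound on $p_t$.

Take $A=\{0\}$. An inactive particle descends from an arrow $(x,s)\to(y,s)$ such that $x$ and some $y+Lu$, $u\neq0$, are both infected. The paths to these two sites separate at an earlier time $s-r$. By a diagrammatic bound and (2.1), such arrows occur at expected rate at most
$$C\int_0^s\sum_{u\ne0}g_{2r}(Lu)\,dr\le Cs/V .$$
Each has a bounded expected number of descendants at time $t$. Integrating over $s$ completes the proof. ∎

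In particular,
$$m_t(A)\le C|A|\quad(t\le Kn),\qquad p_t(A,x)\le C|A|/V\quad(L^2\le t\le Kn),\tag{2.2}$$
and $m_t\to\alpha$ whenever $t\to\infty$ with $t\le T_*$.

**Lemma 2.5.** *Let $A$ be deterministic or Bernoulli, let $B,B'$ be disjoint, and let $t\le Kn$. Then*
$$0\le\operatorname{Cov}\big(A\xrightarrow{t}B,\,A\xrightarrow{t}B'\big)\le C\int_0^t\sum_zp_s(A,z)\sum_{x\in B,\,x'\in B'}\bar g_{t-s}(x-z)\,\bar g_{t-s}(x'-z)\,ds .$$

*Proof.* The lower bound is Harris's inequality. By BK, the covariance is at most the probability that both events occur, but not disjointly. In that case, apply the diagrammatic bound at the last arrow where the two paths separate. ∎

## 3 Decay of the non-zero modes

### 3.1 Intermediate points

For sets $S,A$ and times $T\ge3W$, let $N_s(S,A)$ be the number of sites $z$ with $S\times\{0\}\to(z,s)\to A\times\{T\}$. Put
$$\bar N(S,A)=\frac1W\int_W^{2W}N_s(S,A)\,ds .$$
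By independence and duality, $\mathbb EN_s(S,A)=\sum_zp_s(S,z)\,p_{T-s}(A,z)$.

**Lemma 3.1.** *On $\Lambda$, for $L^2\le W$ and $3W\le T\le T_*$,*
$$\sum_w\mathbb E\big[\,|\bar N(0,w)-\alpha|\,;\,0\xrightarrow{T}w\big]=o(1).$$
*On $\mathbb Z^d$ with $a=0$, the same sum tends to $0$ as $W\to\infty$, uniformly in $T\ge3W$.*

*Proof.* We have $\sum_w\mathbb P(0\xrightarrow{T}w)=m_T\to\alpha$ and $\sum_w\mathbb E\bar N(0,w)\to\alpha^2$.

For $s<s'$, the product $N_sN_{s'}$ counts pairs $(z,s),(z',s')$. Pairs with $(z,s)\to(z',s')$ contribute exactly $m_sm_{s'-s}m_{T-s'}$ to $\sum_w\mathbb E[N_sN_{s'}]$.

For any other pair, the paths from $0$ to $w$ through the two points are disjoint during $[s,s']$. They separate at a time $r<s$ and rejoin at a time $r'>s'$. The diagrammatic bound for these pairs is
$$C\int_0^s\int_{s'}^T\sup_x\bar g_{r'-r}(x)\,dr'\,dr\le C(1+s'-s)^{2-d/2}+CT^2/V .$$
Since $d>4$, the average of this over $s,s'$ tends to $0$. Hence $\sum_w\mathbb E\bar N(0,w)^2\to\alpha^3$, and
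$$\sum_w\mathbb E\big[(\bar N(0,w)-\alpha)^2;\,0\xrightarrow{T}w\big]\to\alpha^3-2\alpha^3+\alpha^3=0 .$$
The Cauchy–Schwarz inequality finishes the proof. On $\mathbb Z^d$ the term $T^2/V$ is absent. ∎

Fix $M$. Call a pair of sets *admissible* if one has at most $T_*$ elements and the other at most $Mn$.

**Proposition 3.2.** *For admissible $S,A$, for $L^2\le W\le T/4$ and for $T\le T_*$,*
$$\mathbb P(S\xrightarrow{T}A)=\frac1{\alpha W}\int_W^{2W}\sum_zp_s(S,z)\,p_{T-s}(A,z)\,ds+o\Big(\frac{|S||A|}V\Big).\tag{3.1}$$

*Proof.* Call $(z,s)$ *doubled* if there are two open paths from $S\times\{0\}$ to $A\times\{T\}$, one of them through $(z,s)$, that are disjoint on an interval of length $L^2$ containing $s$. Let $\mathcal D_s$ be the number of doubled points at time $s$.

Consider the maximal interval $(r,r')$ around $s$ on which the two paths are disjoint. At its lower end, they either start from two points of $S$ or separate at an arrow. By (2.2), these possibilities have total weight at most $C|S|(|S|+T)$. The upper end has weight at most $C|A|(|A|+T)$. In between, each path costs at most $C/V$, even after summing over $z$, because $r'-r\ge L^2$. Therefore
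$$\mathbb E\mathcal D_s\le C\,\frac{|S||A|}V\cdot\frac{(|S|+T)(|A|+T)}V=o\Big(\frac{|S||A|}V\Big).$$

Suppose $S\xrightarrow{T}A$, and choose a connecting path $\gamma$. Let it start at $x$ and be at $w$ at time $3W$, and define $N_s(x,w)$ with final time $3W$. For $s\in[W,2W]$,
$$N_s(x,w)\le N_s(S,A)\le N_s(x,w)+\mathcal D_s .$$
Indeed, a point counted by $N_s(S,A)$ but not by $N_s(x,w)$ lies on a path that is disjoint from $\gamma$ on $[0,s]$ or on $[s,3W]$.

We now sum over the possible $x$ and $w$. The event $(w,3W)\to A\times\{T\}$ is independent of the past and has probability at most $C|A|/V$. Lemma 3.1 then gives
$$\mathbb E\big|\bar N(S,A)-\alpha\mathbf 1\{S\xrightarrow{T}A\}\big|=o(|S||A|/V),$$
which implies (3.1). ∎

### 3.2 The zero mode

Define the *effective mass* of a set by
$$\mu(A)=L^{-2}\int_{L^2}^{2L^2}m_s(A)\,ds .$$
It is subadditive, and $\mu(\{x\})=\alpha+o(1)$.

**Proposition 3.3.** *For admissible $S,A$ and $T_0\le T\le T_*$,*
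$$\mathbb P(S\xrightarrow{T}A)=\frac{\mu(S)\mu(A)}{\alpha V}+o\Big(\frac{|S||A|}V\Big).\tag{3.2}$$
*In particular, $p_T(A,x)=\mu(A)/V+o(|A|/V)$ when $|A|\le Mn$.*

*Proof.* Write $\hat p_s(k)=\sum_xe^{ik\cdot x}p_s(x)$ for $k$ in the dual torus. By (2.2) and Parseval's identity, $\sum_k|\hat p_s(k)|^2\le C$ for $s\in[L^2,T_*]$.

*Step 1: for these $s$ and for $k\ne0$, we have $|\hat p_s(k)|\le(1-c)m_s$.* Let $\phi=|\hat p_s/m_s|^2$. There is a constant $J$ such that at most $J$ frequencies have $\phi\ge1/2$. As $\phi$ is the characteristic function of a symmetric law, $1-\phi(jk)\le j^2(1-\phi(k))$. So if $\phi(k)\ge1-1/(2J^2)$, the frequencies $0,k,\dots,Jk$ are not all distinct. Then $k$ has order at most $J$, and $|1+e^{ik_i}|\le2-c$ for some coordinate $i$.

An infected site stays infected for one unit of time, or infects a given neighbour, with probability bounded below. Hence $p_s\ge c\,p_{s-1}*(\delta_0+\delta_{e_i})$, and
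$$|\hat p_s(k)|\le m_s-c\,m_{s-1}\big(2-|1+e^{ik_i}|\big).$$
This proves the claim.

*Step 2: point sources.* For two points and $W=T/4$, formula (3.1) reads
$$p_T=\frac1{\alpha W}\int_W^{2W}p_s*p_{T-s}\,ds+o(1/V)\qquad(4L^2\le T\le T_*).\tag{3.3}$$
Let $e(t)^2=\sum_{k\ne0}|\hat p_t(k)|^2$. By Step 1 and Parseval, $e(T)\le(1-c)\sup_{[T/2,T]}e+o(1)$. Iterating gives $e(t)=o(1)$ on $[L^{21/10}/2,T_*]$. In (3.3), the non-zero modes contribute at most $e(s)e(T-s)/(\alpha V)$ at each site. Hence
$$p_t(x)=(\alpha+o(1))/V\qquad(L^{21/10}\le t\le T_*).$$

*Step 3: general sets.* Apply (3.1) with $W=L^2$, source $A$ and target $\{x\}$. Step 2 gives $p_t(A,x)=\mu(A)/V+o(|A|/V)$ for $2L^{21/10}\le t\le T_*$. Insert this in (3.1), again with $W=L^2$, to obtain (3.2). ∎

## 4 Reduction to the zero mode

We first show that, for a configuration produced by the dynamics, the effective mass is the number of particles.

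**Lemma 4.1.** *Fix $t>0$ and a continuous $f$. Let the initial set be $\Lambda$, or have at most $Mn$ elements. Then, in probability,*
$$\frac1n\Big(\sum_{x\in\xi_{tn}}f(x/L)-\mu(\xi_{tn})\int f\Big)\to0 .$$
*Also $\mu(\Pi(x))/n\to x$ in probability, uniformly for bounded $x$.*

*Proof.* By duality, $m_s(\Lambda)=V\mathbb P(\xi^0_s\ne\emptyset)\le CV/s$. So the sets $A=\xi_{tn-T_0}$ and $\xi_{tn}$ have size $O(n)$ in probability.

Given $A$, Lemma 2.5 bounds the variance of $\sum_{x\in\xi^A_T}f(x/L)$ by $C|A|T=o(n^2)$ for $T\le T_*$. For $T\in[T_0,T_*]$, Proposition 3.3 gives its mean. Hence, up to errors $o(n)$ in probability,
$$\sum_{x\in\xi_{tn}}f(x/L)=\mu(A)\int f,\qquad|\xi_{tn+T_0}|=\mu(A),\qquad|\xi_{tn+T_0}|=\mu(\xi_{tn}).$$
The last equality is the same argument started at time $tn$. The first claim follows.

Let $q=x/(\alpha n)$. For $L^2\le s\le2L^2$, duality gives
$$\mathbb E\,m_s(\Pi(x))=V\,\mathbb E\big[1-(1-q)^{|\xi^0_s|}\big]=Vq\,m_s+O(Vq^2s)=xn+o(n).$$
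So $\mu(\{0\})|\Pi(x)|-\mu(\Pi(x))$ is non-negative and has mean $o(n)$. As $|\Pi(x)|/n\to x/\alpha$, the second claim follows. ∎

**Proposition 4.2.** *Fix $t,y>0$. For $|A|\le Mn$ and $x=\mu(A)/n$,*
$$\mathbb E\,e^{-y|\xi^A_{tn}|/n}=\mathbb E\,e^{-y|\xi^{\Pi(x)}_{tn}|/n}+o(1).$$

*Proof.* Place at time $tn$ a Bernoulli set of density $1-e^{-y/n}$. The left side is the probability that $A$ is not connected to it. Let $B$ be the set of sites at time $T_0$ that are connected to it. Then $B$ is independent of the time interval $[0,T_0]$. By duality, Lemma 2.5 and (2.1),
$$\mathbb P(z\in B)\le\frac Cn,\qquad\mathbb P(z,z+v\in B)\le\frac C{n^2}+\frac C{n(1+|v|)^{d-2}}\quad(v\neq0).$$

Partition $\Lambda$ into boxes with sides between $\ell=\lceil\log L\rceil$ and $2\ell$, and translate the partition by an independent uniform vector. Let $B_j$ be the part of $B$ in the $j$th box. Condition on $B$ and the partition, and let $E_j=\{A\xrightarrow{T_0}B_j\}$.

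The function $\sum_{i<j}\mathbf 1_{E_i}-\mathbf 1_{\cup_{i<j}E_i}$ is increasing. By Harris's inequality and induction, as in [N],
$$0\le\mathbb P\Big(\bigcap_jE_j^c\Big)-\prod_j\mathbb P(E_j^c)\le\sum_{i<j}\operatorname{Cov}(E_i,E_j).$$
Two sites differing by $v$ lie in different boxes with probability at most $C\min(1,|v|/\ell)$. By Lemma 2.5, the expectation of the right side is at most
$$C|A|\sum_v\min\Big(1,\frac{|v|}\ell\Big)\Big(\frac1{n^2}+\frac1{n(1+|v|)^{d-2}}\Big)\int_0^{T_0}\bar g_{2s}(v)\,ds .$$
By (2.1), this is at most
$$C\Big(\frac{T_0}n+\frac{T_0L^2}V+\sum_v\frac{\min(1,|v|/\ell)}{(1+|v|)^{2d-4}}\Big)=o(1),$$
where we used $d>4$.

By (2.2), $\max_j\mathbb P(E_j)=o(1)$, and $\sum_j\mathbb P(E_j)\le C|B|/n$ has bounded expectation. So the product can be replaced by $\exp(-\sum_j\mathbb P(E_j))$. Applying (3.2) to each $B_j$ yields
$$\mathbb E\,e^{-y|\xi^A_{tn}|/n}=\mathbb E\,e^{-Y\mu(A)/n}+o(1),\qquad Y=\frac1{\alpha n}\sum_j\mu(B_j).$$
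The law of $Y$ does not depend on $A$, and $\mathbb EY\le C$. Thus the right side is a Lipschitz function of $\mu(A)/n$ alone. Apply the same formula to $\Pi(x)$ and use Lemma 4.1. ∎

## 5 Scaling limit

### 5.1 Generator of the zero mode

Let $Q_\delta f(x)=\mathbb Ef(|\xi^{\Pi(x)}_{\delta n}|/n)$. In this section, constants do not depend on $\delta$, while the terms $o(1)$ may.

**Proposition 5.1.** *Fix $K$, and let the first three derivatives of $f$ be bounded by $K$. For $x\le K$ and $\delta\in(0,1]$,*
$$|Q_\delta f(x)-f(x)-\delta\mathcal Lf(x)|\le C\delta^{4/3}+o(1).$$

*Proof.* We omit additive terms $o(1)$. Let $t=\delta n$, $q=x/(\alpha n)$, $Z=|\eta_t|$ and $Z'=|\xi^0_t|$, coupled so that $Z'\le Z$. Any random variables $0\le Z_1\le Z_2$ satisfy
$$\mathbb E(Z_2^2-Z_1^2)\le2\,(\mathbb EZ_2^3)^{1/2}\big(\mathbb E(Z_2-Z_1)\big)^{1/2}.$$
With (1.1), Proposition 2.2 and Lemma 2.4, this shows that both $\mathbb EZ^2/n$ and $\mathbb EZ'^2/n$ equal $\alpha\sigma^2\delta+O(\delta^{3/2})$.

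Using the coupling of Lemma 2.4, define
$$Y=\frac1n|\xi^{\Pi(x)}_t|,\qquad U=\frac1n\sum_{z\in\Pi(x)}|\eta^z_t|,\qquad\Delta=U-Y\ge0 .$$
Since $U$ is a sum of $V$ independent terms, Propositions 2.2 and 2.3 give
$$\mathbb EU=x(1+\upsilon a\delta)+O(\delta^2),\quad\operatorname{Var}U=q\,\mathbb EZ^2=\sigma^2x\delta+O(\delta^{3/2}),\quad\mathbb E(U-\mathbb EU)^4=O(\delta^2).$$

By duality, $\mathbb EY=n\,\mathbb E[1-(1-q)^{Z'}]$, while $\mathbb EU=nq\,\mathbb EZ$. Expanding in $q$,
$$\mathbb E\Delta=nq\,\mathbb E(Z-Z')+\tfrac12nq^2\,\mathbb EZ'^2+O(nq^3\,\mathbb EZ^3)=\kappa x^2\delta+O(\delta^{3/2}).$$
This is the competition term.

We next show that $\Delta$ has negligible fluctuations. Two sites of $\xi^{\Pi(x)}_t$ are either reached by disjoint paths or have a common ancestor in $\Pi(x)$. So BK gives $\operatorname{Var}Y\le q\,\mathbb EZ'^2\le\operatorname{Var}U$. By Hölder's inequality,
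$$\mathbb E\big[|U-\mathbb EU|\,\Delta\big]\le\|U-\mathbb EU\|_4\,\|\Delta\|_1^{1/2}\|\Delta\|_2^{1/2}\le C\delta\,(\mathbb E\Delta^2)^{1/4}.$$
Therefore
$$\mathbb E\Delta^2=\operatorname{Var}Y-\operatorname{Var}U+2\operatorname{Cov}(U,\Delta)+(\mathbb E\Delta)^2\le C\delta\,(\mathbb E\Delta^2)^{1/4}+C\delta^2 .$$
It follows that $\mathbb E\Delta^2$ and $\mathbb E[|U-x|\Delta]$ are $O(\delta^{4/3})$. Taylor's formula now gives
$$\mathbb Ef(Y)=\mathbb Ef(U)-f'(x)\,\mathbb E\Delta+O(\delta^{4/3}),$$
$$\mathbb Ef(U)=f(x)+\delta\big(\upsilon axf'(x)+\tfrac12\sigma^2xf''(x)\big)+O(\delta^{3/2}).$$
Together these prove the claim. ∎

### 5.2 Proof of Theorem 1.3

The limit is self-dual [HW]: the function $H(x,y)=e^{-xy/\alpha}$ satisfies $\mathcal L_xH=\mathcal L_yH$. Fix $y>0$ and let $u_t(x)=\mathbf E_yH(x,X_t)$, where the subscript now denotes the starting point of $X$.

All moments of $X_t$ under $\mathbf E_y$ are bounded on bounded time intervals. Hence so is each $x$-derivative of $u_t$. Itô's formula gives $\partial_tu=\mathcal Lu$, and then $u_t(x)=\mathbf E_xH(X_t,y)$.

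**Proposition 5.2.** *For fixed $t>0$ and $|A|\le Mn$,*
$$\mathbb EH(|\xi^A_{tn}|/n,y)=u_t(\mu(A)/n)+o(1).$$

*Proof.* Fix an integer $k\ge t$, and put $\delta=t/k$ and $x_i=\mu(\xi^A_{i\delta n})/n$. Let $\mathcal F_i$ be the history up to time $i\delta n$. If $f$ is a mixture of decreasing exponentials, Lemma 4.1 and Proposition 4.2 give
$$\mathbb E[f(x_{i+1})\mid\mathcal F_i]-Q_\delta f(x_i)\to0\quad\text{in }L^1.\tag{5.1}$$

Let $\varrho$ be the first $i$ with $x_i>K$. The function $\phi(x)=1-e^{-x/K}$ is increasing and concave. So Jensen's inequality gives $Q_\delta\phi(x)\le\phi(\mathbb EU)\le(1+C\delta)\phi(x)+o(1)$, with $C$ independent of $K$. By (5.1), applied to $1-\phi$,
$$\mathbb P(\varrho\le k)\le C/K+o(1).$$

For $x\le K$ and $s\le t$, we have $u_{s+\delta}=u_s+\delta\mathcal Lu_s+O(\delta^2)$. Proposition 5.1 then gives $|Q_\delta u_s(x)-u_{s+\delta}(x)|\le C_K\delta^{4/3}+o(1)$. Each $u_s$ is a mixture of exponentials, so we may telescope $u_{t-i\delta}(x_i)$ up to $i=k\wedge\varrho$ using (5.1). We obtain
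$$|\mathbb Eu_0(x_k)-u_t(x_0)|\le C/K+C_Kk^{-1/3}+o(1).$$
Let $L$, then $k$, then $K$ tend to infinity. By Lemma 4.1, $x_k$ can be replaced by $|\xi^A_{tn}|/n$. ∎

*Proof of Theorem 1.3.* Put $h_L=\mathbb EH(|\xi^\Lambda_{tn}|/n,y)$. Since $\Lambda\supset\Pi(x)$, Proposition 5.2 gives $\limsup h_L\le u_t(x)$ for every $x$. Applying it instead to the set $\xi^\Lambda_{\varepsilon n}$, which has size $O(n)$ in probability, gives $\liminf h_L\ge u_{t-\varepsilon}(\infty)$.

The function $u_t(\infty)=\mathbf E_\infty H(X_t,y)$ is continuous for $t>0$. Hence $|\xi^\Lambda_{tn}|/n$ converges in law to $X_t$. The Markov property, Proposition 5.2 and Lemma 4.1 extend this to finitely many times by induction. Lemma 4.1 also supplies the test function $f$. ∎

## 6 Plateau

*Proof of Theorem 1.2.* Fix $t>0$ and $x\le1$, and let $q=x/(\alpha n)$. By duality and Proposition 2.2,
$$\frac1n\mathbb E|\xi^{\Pi(x)}_{tn}|=n\,\mathbb E\big[1-(1-q)^{|\xi^0_{tn}|}\big]=\frac x\alpha\,m_{tn}+O(x^2).\tag{6.1}$$
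The second moment of $|\xi^{\Pi(x)}_{tn}|/n$ is bounded, by Lemma 2.4. So Proposition 5.2 shows that the left side tends to $\mathbf E_xX_t$. Dividing by $x$ and letting $x\downarrow0$, we see that $\Phi$ exists and that $m_{tn}\to\alpha\Phi(bt)$.

For spatial uniformity, write $p_{tn}(z)=\mathbb E\,p_{T_0}(A,z)$ with $A=\xi^0_{tn-T_0}$. On $\{|A|\le Mn\}$, Proposition 3.3 shows that the contribution is independent of $z$ up to $o(1/V)$. By (2.2), the complement contributes at most
$$\frac CV\,\mathbb E\big[|A|;|A|>Mn\big]\le\frac C{MV},$$
with $C$ independent of $M$. Letting $M\to\infty$ proves the first claim.

The middle expression in (6.1) is concave in $x$ for all $0\le x\le\alpha n$, so $\mathbf E_x\mathcal X_t$ is concave too. Monotone convergence and (1.2) with $h(y)=y$ give
$$\int_0^\infty\Phi(t)\,dt=\int_0^\infty e^{\theta y-y^2/2}\,dy<\infty .$$
In particular, $\alpha\Phi(bt_0)<1/2$ for some $t_0$. Since $m_{s+t}\le m_sm_t$, the functions $t\mapsto m_{tn}$ decay exponentially, uniformly for large $L$. Dominated convergence proves the second claim. ∎

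Finally, suppose that $\upsilon=0$. Then $\theta=0$ for every $a$, and the torus susceptibility is asymptotic to $cn$ with $c>0$ independent of $a$. For $a<0$, however, Lemma 2.4 and Theorem 2.1(iv) bound it by $Cn/|a|$, with $C$ independent of $a$. This is a contradiction for large $|a|$, so $\upsilon>0$.

## Appendix A. Proof of Proposition 2.3

We work on $\mathbb Z^d$, with $a=0$ in the first two steps. Write $\eta^S$ for the process started from $S$.

*Step 1: for finite $S$, $\mathbb E^0|\eta^S_T|$ converges as $T\to\infty$.* On $\{S\xrightarrow{T}w\}$, choose $x\in S$ with $x\xrightarrow{T}w$. A point counted by $N_s(S,w)$ but not by $N_s(x,w)$ lies on a path from another point of $S$. That path stays disjoint from a path from $x$ to $w$ until after time $s$.

For $s\ge W$, a diagrammatic bound shows that the expected number of such points, summed over $w$, is at most $C|S|^2\int_W^\infty r^{-d/2}dr$. With Lemma 3.1,
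$$\alpha\,\mathbb E^0|\eta^S_T|-\frac1W\int_W^{2W}\mathbb E^0|\eta^S_s|\;\mathbb E^0|\eta_{T-s}|\,ds\to0$$
as $W\to\infty$, uniformly in $T\ge3W$. For fixed $W$, the second term converges as $T\to\infty$. The claim follows.

*Step 2: pivotal points.* For finite sets $A,B$, let
$$\Psi(A,B)=\#\{x:|A\cap(B+x)|=1\}=\sum_{z\in A,\,z'\in B}\mathbf 1\big\{(A-z)\cap(B-z')=\{0\}\big\}.$$
Let $\tilde\eta$ be an independent copy of $\eta$. We claim that $\mathbb E^0\Psi(\eta_s,\tilde\eta_{s'})$ converges as $s,s'\to\infty$, and we call the limit $\alpha\upsilon$.

Define $\Psi_r$ by testing the intersection only within distance $r$ of the origin. By a diagrammatic bound, the expected number of $z$ with $z,z+v\in\eta_s$ is at most $C|v|^{2-d}$ for $v\ne0$. Hence
$$\mathbb E^0|\Psi_r-\Psi|\le C\sum_{|v|>r}|v|^{4-2d},$$
which tends to $0$ uniformly in $s,s'$.

Now $\Psi_r$ is a finite bilinear combination of the numbers of occurrences of non-empty local patterns in the two sets. By inclusion–exclusion, each such number is a finite linear combination of counts $\#\{z:\eta_s\cap(S+z)\ne\emptyset\}$. By duality, these counts have mean $\mathbb E^0|\eta^S_s|$. So Step 1 proves the claim.

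*Step 3: variation of the recovery rate.* A point at time $s$ is pivotal for $0\xrightarrow{t}x$ exactly when it is the only point counted by $N_s(0,x)$. Russo's formula therefore shows that the derivative of $\mathbb E|\eta_t|$ in the recovery rate is
$$-\int_0^t\mathbb E\Psi(\eta_s,\tilde\eta_{t-s})\,ds .$$
Since $\sum_x|A\cap(B+x)|=|A||B|$, we have $|\Psi(A',B')-\Psi(A,B)|\le|A'||B'|-|A||B|$ whenever $A\subset A'$ and $B\subset B'$. By Proposition 2.2, the integrand thus changes by $O(t/n)$ as the recovery rate moves from $1$ to $1-a/n$. It is also bounded.

Take $t=\delta n$ and integrate over the recovery rate. By Step 2,
$$\mathbb E|\eta_t|-\mathbb E^0|\eta_t|=\alpha\upsilon a\delta+O(\delta^2)+o(1).$$
Together with (1.1), this proves the proposition. ∎
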